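\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Gtp}{\Gamma_{\mathrm{tp}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\dive}{div}

\title[Two-phase points in the Alt-Phillips problem]{Regularity at two-phase points in the Alt-Phillips problem with negative exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
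We consider sign-changing minimizers of the Alt-Phillips functional with exponent $\gamma\in(-2,0)$. In every dimension, we prove that near each point where the two phases meet, both free boundaries are graphs of class $C^{1,\sigma}$, with $\sigma=\frac{2-3\gamma}{4-2\gamma}$. Branch points are included, and no flatness is assumed.

The Alt-Caffarelli-Friedman formula fails in this range. We replace it by a local gradient estimate of Modica type and a two-point maximum principle on the sphere. Together they show that every sign-changing global minimizer with natural growth is one-dimensional.
\end{abstract}

\maketitle

\section{Introduction}

The two-phase Alt-Phillips problem consists in minimizing, with no constraint on the sign, the functional
\[
\J(u,U):=\int_U\big(|\nabla u|^2+W(u)\big)\,dx,\qquad
W(t):=\lambda_+t^\gamma\ind_{\{t>0\}}+\lambda_-|t|^\gamma\ind_{\{t<0\}},
\]
where $\lambda_\pm>0$ and $\gamma\in(-2,2)$. Given an open set $D\subset\R^d$, $d\ge2$, we call $u\in H^1_{\rm loc}(D)$ a minimizer in $D$ if $\J(u,U)<\infty$ and $\J(u,U)\le\J(v,U)$ whenever $U\Subset D$ is open and $v-u\in H^1_0(U)$. We write
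\[
\Omega^\pm:=\{\pm u>0\},\qquad \Gamma^\pm:=\partial\Omega^\pm\cap D,\qquad \Gtp:=\Gamma^+\cap\Gamma^-.
\]
Near a point of $\Gamma^\pm\setminus\Gtp$ the minimizer has a sign, and the one-phase theory started in \cite{AP} applies. The new difficulty lies at the two-phase points $\Gtp$, and especially at the branch points, where $\Gamma^+$ and $\Gamma^-$ separate and a region $\{u=0\}$ opens between them. For non-negative exponents, this has been studied in several cases:
\begin{enumerate}[(i)]
\item for $\gamma=0$, the problem of Alt, Caffarelli and Friedman \cite{ACF}, the free boundaries are $C^{1,\alpha}$ near every two-phase point, by a theorem of De Philippis, Spolaor and Velichkov \cite{DSV};
\item for $\gamma=1$, they are $C^1$ near branch points, by a theorem of Shahgholian, Uraltseva and Weiss \cite{SUW};
\item for $\gamma\in(0,1)$, Lindgren and Petrosyan \cite{LP} proved $C^1$ regularity in the plane.
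\end{enumerate}
See also \cite{FoS} for $\gamma\in(1,2)$ and \cite{AU,B} for quasilinear operators.

The theory for $\gamma\in(-2,0)$ was initiated by De Silva and Savin \cite{DS}. For non-negative minimizers, they proved that the free boundary is $C^{1,\alpha}$ outside a closed set of dimension at most $d-3$. Carducci and Tortone \cite{CT} showed that its regular part is $C^\infty$ (see also \cite{CLW}). To our knowledge, no regularity result is available at two-phase points for any negative exponent, even in the plane. In this paper we settle this question for all $\gamma\in(-2,0)$ and all $d\ge2$.

\subsection{The auxiliary function and the one-dimensional solutions}
From now on $\gamma\in(-2,0)$, and
\[
\beta:=\frac2{2-\gamma},\qquad s:=\beta\gamma\in(-1,0),\qquad
\sigma:=\frac{1-s}2=\frac{2-3\gamma}{4-2\gamma}\in\Big(\frac12,1\Big).
\]
Notice that $-s<\sigma$. Let $\psi(\pm t):=\pm(\sqrt{\lambda_\pm}\,t/\beta)^\beta$ for $t\ge0$, so that $(\psi')^2=W(\psi)$ away from $0$. As in the one-phase theory, we write $u=\psi(w)$. Then
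\[
\J(u,U)=\int_U\omega(w)\big(|\nabla w|^2+1\big)\,dx,\qquad \omega:=W\circ\psi,
\]
where $\omega(0)=0$ and $\omega(\pm t)=\mu_\pm t^s$ for $t>0$, with constants $\mu_\pm>0$. The letters $u$ and $w$ will always be related in this way. Minimality is preserved by the rescaling $w\mapsto w(x_0+r\,\cdot)/r$. Replacing $u$ by $-u$ only exchanges $\lambda_+$ and $\lambda_-$, so every statement on $\Omega^+$ has a counterpart for $\Omega^-$.

For $c\ge0$, the increasing one-dimensional solution with $(u')^2=W(u)+c$ is given by $G_c(w)=x_d$, where $G_c(t):=\int_0^t(1+c/\omega)^{-1/2}$. We will often use that
\begin{equation}\label{e:G}
G_c(rt)=r\,G_{cr^{-s}}(t),\qquad |G_c(t)-G_{c'}(t)|\le C|c-c'|\,|t|^{1-s}.
\end{equation}
Constants may depend on $d,\gamma,\lambda_\pm$ and on the exponent $\alpha$ fixed in each statement. We set $t_\pm:=\max\{\pm t,0\}$ and $H:=\{x_d=0\}$, and $\med$ denotes the median of three numbers.

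\subsection{Regularity at two-phase points}
Our main result is the following.

\begin{theorem}\label{t:main}
Let $\gamma\in(-2,0)$, let $u$ be a minimizer in $D\subset\R^d$, and let $x_0\in\Gtp$. Then, up to a rotation, there are functions $h^-\le h^+$ of class $C^{1,\sigma}$ such that, in a neighborhood of $x_0$,
\[
\Omega^+=\{x_d>h^+(x')\},\qquad \Omega^-=\{x_d<h^-(x')\}.
\]
\end{theorem}

Thus all singularities are one-phase singularities. Combining Theorem \ref{t:main} with \cite[Theorem 2.3]{DS} and \cite[Theorem 1.1]{CT}, recalled above, we find that $\Gamma^+$ and $\Gamma^-$ are $C^{1,\sigma}$ hypersurfaces outside a closed set of dimension at most $d-3$ which does not meet $\Gtp$.

Near a flat point, the problem linearizes to the thin obstacle problem with weight $|x_d|^s$. This gives $C^{1,\alpha}$ regularity for every $\alpha<\sigma$. As in \cite{DSV}, one-phase points are treated by starting from the nearest two-phase point. To reach $\alpha=\sigma$, we use the hodograph form of the energy from \cite[Section 2]{CT} and an almost monotonicity formula. For Bernoulli problems, the exponent $1/2$ was reached by related arguments in \cite{CLS,FV}.

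\begin{remark}[The exponent $\sigma$]
The exponent $\sigma$ tends to $1/2$ as $\gamma\to0$ and to $1$ as $\gamma\to-2$. It is optimal for the linearized problem, which has a solution with trace $(x_1)_+^{1+\sigma}$ (see \cite{CSS}). We do not construct a minimizer of $\J$ with exactly this behavior.
\end{remark}

\subsection{Sign-changing global minimizers}
For $\gamma=0$, the blow-ups at two-phase points are classified by the monotonicity formula of \cite{ACF}. For $\gamma<0$ the functions $u_\pm$ are superharmonic in their phases, and that formula fails already for $u=\psi(x_d)$. Moreover, as $\gamma\to-2$ the normalized energy of each phase converges to a perimeter \cite[Theorem 2.4]{DS}, so one might expect singular interfaces in high dimension. The next theorem excludes them.

\begin{theorem}\label{t:liouville}
Let $\gamma\in(-2,0)$ and let $u$ be a minimizer in $\R^d$ which takes both signs and satisfies $|u(x)|\le C(1+|x|)^\beta$. Then there are a unit vector $e$ and numbers $t_1\le t_2$ such that
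\[
w(x)=(x\cdot e-t_2)_+-(x\cdot e-t_1)_-.
\]
\end{theorem}

The closest earlier argument is due to Bayrami \cite{B}, who treats the $p$-Laplace Bernoulli problem by combining a gradient bound with a geometric maximum principle. In that work the bound implies that each phase is a one-sided perimeter minimizer, through a flux with non-negative divergence. In our setting the bound $|\nabla w|\le1$ gives $\Delta w\le0$ in $\Omega^+$, which is the wrong sign for this purpose. We work instead with a function of two points, one in each phase. This combines Frankel's second variation argument \cite{F} with the comparison with one-dimensional solutions used, for instance, in \cite{AX}. No regularity of the one-phase free boundaries is needed.

\subsection{A local gradient estimate}
Both theorems rely on the following estimate, which also gives the optimal regularity of minimizers.

\begin{theorem}\label{t:gradient}
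Let $\gamma\in(-2,0)$ and let $u\in L^2(B_2)$ be a minimizer in $B_2$. Then
\[
|u|\le C_0\quad\text{and}\quad|\nabla u|^2\le W(u)+C_0\qquad\text{a.e. in }B_{1/2},
\]
where $C_0$ depends only on $d,\gamma,\lambda_\pm$ and $\|u\|_{L^2(B_2)}$. In particular, $w\in C^{0,1}(B_{1/2})$ and $u\in C^{0,\beta}(B_{1/2})$.
\end{theorem}

This is a local version of Modica's inequality \cite{M,CGS}. A local bound for the Allen-Cahn equation appears in \cite{HT}. Here we need one that does not depend on the derivatives of the potential.

\subsection{Structure of the paper}
Section \ref{s:min} contains the proof of Theorem \ref{t:gradient}, a comparison principle, and the basic facts on blow-ups. Flat two-phase points are studied in Section \ref{s:flat}. In Section \ref{s:cones} we classify the sign-changing cones and deduce Theorems \ref{t:main} and \ref{t:liouville}.

\section{Regularity and compactness of minimizers}\label{s:min}

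In this section we establish the properties of minimizers that do not require flatness.

\subsection{The gradient estimate}
We begin with smooth potentials. The forcing term $f$ below will allow us to select a given minimizer in the approximation.

\begin{lemma}\label{l:bernstein}
Let $V\in C^2(\R)$ be non-negative, and assume that $\R$ is a union of four intervals on each of which $V$ is monotone. Let $v\in C^3(\overline B_1)$ with $|v|\le M$, where $M\ge1$, and set
\[
P:=|\nabla v|^2-V(v),\qquad f:=\Delta v-\tfrac12V'(v),\qquad I:=\int_{-M}^M\sqrt V.
\]
Assume that
\begin{equation}\label{e:forcing}
|f|\big(1+\sqrt{V(v)}\big)\le1\quad\text{and}\quad|2\nabla v\cdot\nabla f-V'(v)f|\le1+P\qquad\text{in }\{P>0\}.
\end{equation}
Then $P\le C(M^2+I)$ in $B_{1/2}$, with $C$ depending only on $d$.
\end{lemma}

\begin{proof}
We have $\Delta P=2|\nabla^2v|^2-\frac12V'(v)^2+2\nabla v\cdot\nabla f-V'(v)f$ and $2\nabla^2v\nabla v=\nabla P+V'(v)\nabla v$. Hence, where $\nabla v\neq0$,
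\begin{equation}\label{e:modica}
LP\ge2\nabla v\cdot\nabla f-V'(v)f,\qquad L:=\Delta-\frac{V'(v)}{|\nabla v|^2}\nabla v\cdot\nabla.
\end{equation}
Let $x_0$ maximize $(1-|x|)^2P(x)$, and set $c:=P(x_0)/2$ and $\rho:=(1-|x_0|)/4$. We may assume $\rho>0$ and $c\ge1$. Then $P\le4c$ in $B_\rho(x_0)$, and it suffices to prove that $c\rho^2\le C(M^2+I)$.

Set $a:=8c/\rho$ and, for $|t|\le M$,
\[
\Lambda(t):=\int_{-M}^t\Big(\frac{2c|V'|}{(V+c)^2}+\frac1M\Big),\qquad
k:=\frac ac(e^\Lambda-1),\qquad g(t):=\int_{-M}^tk\sqrt{V+c}.
\]
The monotonicity assumption gives $0\le\Lambda\le10$, so $0\le k\le C/\rho$ and $0\le g\le C(I+M\sqrt c)/\rho$. If $g(M)\ge c$, then $c\rho\le C(I+M\sqrt c)$ and we are done. Otherwise, the function
\[
Z:=P+g(v)-4c\rho^{-2}|x-x_0|^2
\]
satisfies $Z(x_0)\ge2c$, and $Z<c$ on $\partial B_\rho(x_0)$. So it has an interior maximum point, and there $c<P\le4c$. At that point
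\begin{align*}
L(g(v))&=k'\sqrt{V+c}\,(V+P)+\frac{kV'(P-c)}{2\sqrt{V+c}}+k\sqrt{V+c}\,f\\
&\ge\Big(2e^\Lambda-\frac32(e^\Lambda-1)\Big)\frac{a|V'|}{\sqrt{V+c}}+\frac{a\sqrt c}M-\frac{C\sqrt c}\rho,
\end{align*}
and the factor in parentheses is at least $1$. Moreover,
\[
L\big(4c\rho^{-2}|x-x_0|^2\big)\le\frac{8cd}{\rho^2}+\frac{a|V'|}{\sqrt{V+c}},\qquad LP\ge-5c.
\]
Therefore $0\ge LZ\ge a\sqrt c/M-Cc/\rho^2$, that is, $\rho\sqrt c\le CM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gradient}]
Norms are taken in $L^2(B_{3/2})$. Fix a small $\kappa>0$ and $\varphi\in C^\infty_c(\R^d)$ with $\|u-\varphi\|\le\kappa$. Let $T$ be smooth, with $T=0$ on $[-\kappa,\kappa]$, $0\le T'\le1$, and $T'=1$ outside $[-2\kappa,2\kappa]$. For $\eta<\kappa$, choose a smooth $V_\eta$ with four intervals of monotonicity, such that $0\le V_\eta\le W$ and $V_\eta=W$ outside $(-\eta,\eta)$. Given $\delta>0$, let $v_\eta$ minimize
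\[
\int_{B_{3/2}}\Big(|\nabla v|^2+V_\eta(v)+\delta\,(T(v)-\varphi)^2\Big)\,dx\qquad\text{in }u+H^1_0(B_{3/2}).
\]
Then $v_\eta$ is smooth and $\Delta v_\eta=\frac12V_\eta'(v_\eta)+f$, with $f=\delta(T(v_\eta)-\varphi)T'(v_\eta)$.

Along a sequence $\eta\to0$, the functions $v_\eta$ converge to some $\bar v$, weakly in $H^1$, in $L^2$ and a.e. Comparison with $u$ and Fatou's lemma give
\[
\J(\bar v,B_{3/2})+\delta\|T(\bar v)-\varphi\|^2\le\J(u,B_{3/2})+\delta\|T(u)-\varphi\|^2.
\]
Since $u$ is a minimizer, $\|T(\bar v)-\varphi\|\le\|T(u)-\varphi\|$. Hence $\|\bar v-u\|\le C\kappa$, whatever the value of $\delta$.

If $\delta\sup|\varphi|\le1$, then $\Delta(|v_\eta|-1)_+\ge-C$. So $|v_\eta|\le M:=C(1+\|u\|)$ in $B_1$ for small $\eta$. The function $f$ is supported in $\{|v_\eta|\ge\kappa\}$, where $V_\eta(v_\eta)$ and $V_\eta'(v_\eta)$ are bounded independently of $\eta$. Thus \eqref{e:forcing} holds if $\delta$ is small in terms of $M$, $T$ and $\varphi$. As $\gamma>-2$, we have $\int_{-M}^M\sqrt W<\infty$, and Lemma \ref{l:bernstein} gives $|\nabla v_\eta|^2\le W(v_\eta)+C_0$ in $B_{1/2}$. This means that $G_{C_0}(\psi^{-1}(v_\eta))$ is $1$-Lipschitz there. We let $\eta\to0$ and then $\kappa\to0$.
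\end{proof}

In particular $\Omega^\pm$ are open, and in these sets $u$ is a smooth solution of $\Delta u=\frac12W'(u)$. For any $c\ge0$, the function $z=G_c(w)$ then solves
\begin{equation}\label{e:z}
\Delta z=b\,(1-|\nabla z|^2)\quad\text{in }\Omega^\pm,\qquad b:=\frac s{2w}\Big(1+\frac c{\omega(w)}\Big)^{-1/2}.
\end{equation}

\subsection{A comparison principle}
For $c\ge0$ and $K\in\R$, we set
\[
p(t):=c-K\int_0^t\omega,\qquad G_{c,K}(t):=\int_0^t(1+p/\omega)^{-1/2}.
\]
We use $G_{c,K}$ only on intervals $[-t_0,t_0]$ such that $|p|\le\omega/2$ for $0<|t|\le t_0$. There,
\begin{equation}\label{e:GK}
|G_{c,K}(t)-G_c(t)|\le C|K|t^2.
\end{equation}
The next lemma is a two-phase form of the calibration argument in \cite[Proposition 4.4]{DS}.

\begin{lemma}\label{l:comp}
Let $u$ be a minimizer in $D$ and let $U\Subset D$ be open. Let $K>0$, and let $q$ be of class $C^2$ near $\overline U$, with $|\nabla q|\le1$ and $|\Delta q|\le K/3$. In each of the following cases, if the inequality holds on $\partial U$, then it holds in $U$:
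\begin{enumerate}[\rm(i)]
\item $G_{c,K}(w)\le q$, provided that $|\nabla q|=1$, $|w|\le t_0$ and $q\ge G_{c,K}(-t_0)$;
\item $G_{c,-K}(w)\ge q$, provided that $|\nabla q|=1$, $|w|\le t_0$ and $q\le G_{c,-K}(t_0)$;
\item $G_{0,K}(w_+)\le q_+$, provided that $|\nabla q|=1$ in $\{q\ge0\}$ and $w\le t_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Case (ii) is case (i) for $-u$. In case (i), let $E:=\{x\in U:G_{c,K}(w)>q\}$ and $\phi:=G_{c,K}^{-1}(q)$ in $E$. In case (iii), use the same definitions with $c=0$, $w_+$ and $q_+$. Replacing $w$ by $\phi$ in $E$ gives a Lipschitz competitor of finite energy.

Let $A(t):=2\int_0^t\sqrt{\omega(\omega+p)}$. For every Lipschitz function $f$ with $|f|\le t_0$,
\[
\omega(f)\big(|\nabla f|^2+1\big)\ge\nabla\big(A(f)\big)\cdot\nabla q-p(f)\qquad\text{a.e.}
\]
In $\{f\ne0\}$ this follows by expanding $|\sqrt\omega\,\nabla f-\sqrt{\omega+p}\,\nabla q|^2\ge0$, and in $\{f=0\}$ it reads $0\ge-c$. For $f=\phi$ equality holds a.e. in $E$, because $\{\phi=0\}$ is negligible in case (i) and $c=0$ in case (iii). By minimality and an integration by parts,
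\[
0\ge\int_E\Big(\nabla\big(A(w)-A(\phi)\big)\cdot\nabla q-p(w)+p(\phi)\Big)dx
=\int_E\int_{\phi(x)}^{w(x)}\big(K\omega(t)-A'(t)\Delta q(x)\big)\,dt\,dx.
\]
Since $0\le A'\le\sqrt6\,\omega$, the last integrand is positive. Hence the open set $E$ is empty.
\end{proof}

We deduce non-degeneracy and a one-sided free boundary condition. Both hold at one-phase and at two-phase points.

\begin{lemma}\label{l:nondeg}
Let $u$ be a minimizer in $D$, let $x_0\in\Gamma^+$, and let $B_r(x_0)\Subset D$.
\begin{enumerate}[\rm(a)]
\item We have $\sup_{B_r(x_0)}w\ge r/C$.
\item If $B$ is an open ball with $x_0\in\partial B$ and $A>0$, then the inequality $w+Aw^{1-s}\le\dist(\cdot,B)$ fails at some point of $\Omega^+\cap B_r(x_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Assume $x_0=0$ and $r=1$. Take a smooth $q$, equal to $|x|-\frac12$ outside $B_{1/4}$ and negative in $B_{1/4}$, with $|\nabla q|\le1$. Fix $K:=3\sup|\Delta q|$ and then a small $t_0$. If $w\le t_0$ in $B_1$, Lemma \ref{l:comp}(iii) gives $w\le0$ in $B_{1/2}$, which is false.

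(b) Suppose that the inequality holds in all of $\Omega^+\cap B_r(x_0)$. Let $B'\subset B$ be a smaller ball tangent to $B$ at $x_0$, and let $q$ be the signed distance to $\partial B'$, positive outside $B'$. Choose $K$ large and then decrease $r$. On the compact set $\overline{\Omega^+}\cap\partial B_r(x_0)$ we have $G_{0,K}(w)<q$. Indeed, where $w>0$ this follows from \eqref{e:GK}, as $1-s<2$. Where $w=0$ it holds because the point is outside $B$ and different from $x_0$. So $G_{0,K}(w_+)\le(q-\tau)_+$ on $\partial B_r(x_0)$ for some $\tau>0$. By Lemma \ref{l:comp}(iii), $w\le0$ near $x_0$, a contradiction.
\end{proof}

\subsection{Blow-ups and blow-downs}
By a minimizing cone we mean a minimizer in $\R^d$ for which $w$ is $1$-homogeneous.

\begin{lemma}\label{l:blowup}
\begin{enumerate}[\rm(a)]
\item A uniformly bounded sequence of minimizers in a ball has locally bounded energy, and a subsequence converges locally uniformly to a minimizer.
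\item If $u$ is a minimizer and $x_0\in\Gtp$, then $w(x_0+r\,\cdot)/r$ converges locally uniformly, along a sequence $r\to0$, to a sign-changing minimizing cone.
\item If $u$ is as in Theorem \ref{t:liouville}, the same holds along a sequence $r\to\infty$, for every $x_0\in\R^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Theorem \ref{t:gradient}, the functions $w_k$ are locally uniformly Lipschitz, and we may assume $w_k\to w$. Let $B_\rho$ be a smaller concentric ball and $\eta:=(|x|-\rho)_+$. The competitor $\med(-L\eta,w_k,L\eta)$, with $L$ large, shows that $\J(u_k,B_\rho)$ is bounded.

Let $v\in u+H_0^1(B_\rho)$, and let $\eps_k$ be the supremum of $|w_k-w|$ on a fixed slightly larger ball. For $\tau\in[1,2]$, extend $v$ outside $B_\rho$ by $\psi(\med(w-\tau\eta,w_k,w+\tau\eta))$. This function equals $u_k$ where $\eta\ge\eps_k$, so
\[
\J(u_k,B_\rho)\le\J(v,B_\rho)+C\int_{\{0<\eta<\eps_k\}}\big(\omega(w+\tau\eta)+\omega(w-\tau\eta)\big)\,dx.
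\]
Since $s>-1$, we have $\int_1^2\omega(w\pm\tau\eta)\,d\tau\le C\eta^s$. After averaging in $\tau$, the last term is at most $C\eps_k^{1+s}$. We conclude by lower semicontinuity.

(b), (c) Assume $x_0=0$. As in \cite{W,DS}, let
\[
\Phi(r):=r^{-d-s}\J(u,B_r)-\beta r^{-d-s-1}\int_{\partial B_r}u^2,
\]
and let $\tilde u$ be the $\beta$-homogeneous extension of $u|_{\partial B_r}$. Using $s+2=2\beta$, for a.e. $r$ we compute
\[
\Phi'(r)=\frac{d+s}{r^{d+s+1}}\big(\J(\tilde u,B_r)-\J(u,B_r)\big)+\frac1{r^{d+s}}\int_{\partial B_r}\Big(\partial_ru-\frac{\beta u}r\Big)^2.
\]
Both terms are non-negative. By (a), $\Phi$ is bounded as $r\to0$ in case (b) and as $r\to\infty$ in case (c). Hence the limits of the rescalings are homogeneous minimizers. They take both signs by Lemma \ref{l:nondeg}(a).
\end{proof}

\section{Regularity of flat free boundaries}\label{s:flat}

In this section we prove Theorem \ref{t:main} under a flatness assumption.

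\begin{proposition}\label{p:flat}
There is $\bar\eps>0$ with the following property. If $u$ is a minimizer in $B_2$ with $0\in\Gtp$ and $|w-x_d|\le\bar\eps$ in $B_2$, then the conclusion of Theorem \ref{t:main} holds at the origin.
\end{proposition}

\subsection{The excess}
Fix $c\ge0$, and set $z:=G_c(w)$ and $m:=\omega\circ G_c^{-1}+c$. In particular $m(0)=c$. Almost everywhere, including in $\{u=0\}$,
\[
|\nabla u|^2+W(u)=m(z)|\nabla z-e_d|^2+2m(z)\partial_dz-c.
\]
The last two terms form a null Lagrangian. Therefore $z$ minimizes
\[
\E(f,U):=\int_Um(f)|\nabla f-e_d|^2\,dx
\]
under compactly supported Lipschitz perturbations. If $c$ and $\eps$ are small, then
\begin{equation}\label{e:cacc}
|z-x_d|\le\eps\ \text{ in }B_1\qquad\Longrightarrow\qquad\E(z,B_{3/4})\le C\eps^2.
\end{equation}
To see this, compare $z$ with $\med(x_d-\eps\eta,z,x_d+\eps\eta)$, where $\eta\ge0$ is smooth, vanishes in $B_{3/4}$ and equals $2$ outside $B_{7/8}$.

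Next, let $\zeta$ be a test function whose support does not meet $\Gtp$. Near each point of this support $u$ has a sign. By a partition of unity, the first variation along $\zeta e_d$ vanishes for the positive phase alone:
\[
\int_{\Omega^+}\Big(\big(|\nabla u|^2+W(u)\big)\partial_d\zeta-2\,\partial_du\,\nabla u\cdot\nabla\zeta\Big)dx=0.
\]
Writing $z=x_d+\eps v$ and expanding, we get
\begin{equation}\label{e:inner}
\Big|2\int_{\Omega^+}m(z)\nabla v\cdot\nabla\zeta\,dx+\frac c\eps\int_{\Omega^+}\partial_d\zeta\,dx\Big|\le3\eps\int_{\Omega^+}m(z)|\nabla v|^2|\nabla\zeta|\,dx.
\end{equation}

\subsection{The linearized problem}
Consider functions $g$ on $B_{3/4}\setminus H$ which belong to $H^1(|x_d|^sdx)$ on each half-ball. We denote by $g(x+)$ and $g(x-)$ the traces at $x\in H$ from above and from below, and we set $[g](x):=g(x-)-g(x+)$. For $\ell\in[0,\infty)$, we call $g$ admissible if $[g]\ge0$, and we define
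\[
\LL_\ell(g):=\int_{B_{3/4}\setminus H}\omega(x_d)|\nabla g|^2\,dx+\ell\int_{B_{3/4}\cap H}[g]\,dx'.
\]
For $\ell=\infty$, we call $g$ admissible if $[g]=0$, and we omit the second integral. Finally, let $\Theta(t):=\frac12\int_0^t1/\omega$.

\begin{lemma}\label{l:linear}
Let $v$ minimize $\LL_\ell$ among the admissible functions that agree with it outside $B_{1/2}$. Then, in $B_{1/2}$, the function $v$ is continuous up to $H$ from each side. If $v(0\pm)=0$, there are $\xi\in\R^{d-1}$ and a real number $N\ge-\ell$ such that
\[
v(x)=\xi\cdot x'+N\Theta(x_d)+O(|x|^{1+\alpha})\qquad\text{for every }\alpha<\sigma.
\]
If in addition $[v]\equiv0$, this holds with $\alpha=1$.
\end{lemma}

\begin{proof}
We first recall an expansion for weak solutions of $\dive(|t|^s\nabla Y)=0$ in a ball of $\R^{d-1}\times\R$ (compare \cite{TTV,CT}). By difference quotients and the H\"older estimate of \cite{FKS}, all derivatives of $Y$ in $x'$ are continuous. Integrating $\partial_t(t^s\partial_tY)=-t^s\Delta_{x'}Y$ twice, we obtain
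\begin{equation}\label{e:ode}
Y(x',t)=Y(x',0)+a(x')\,t^{1-s}+O(t^2)\qquad\text{for }t>0,
\end{equation}
where $Y(\cdot,0)$ and $a$ are smooth. If $Y$ is even in $t$, then $a=0$.

For finite $\ell$, the quantity $\LL_0(v+\ell\Theta)-\LL_\ell(v)$ depends only on the values of $v$ outside $B_{1/2}$. So we may assume $\ell\in\{0,\infty\}$. For $t>0$, let
\[
X(x',t):=\frac{\mu_+v(x',t)+\mu_-v(x',-t)}{\mu_++\mu_-},\qquad Y(x',t):=v(x',-t)-v(x',t).
\]
The energy is a combination, with positive coefficients, of $\int t^s|\nabla X|^2$ and $\int t^s|\nabla Y|^2$. In these variables, $\Theta$ corresponds to $X=0$ and to a negative multiple of $t^{1-s}$ for $Y$.

The trace of $X$ is unconstrained, so its even extension satisfies \eqref{e:ode} with $a=0$. If $[v]\equiv0$, then \eqref{e:ode} applies to the odd extension of $Y$. If $\ell=0$, the even extension of $Y$ solves the thin obstacle problem with weight $|t|^s$ and zero obstacle. By \cite{CSS}, in the form stated in \cite[Theorem 2.1]{FS}, locally and up to $\{t=0\}$ we have
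\[
\nabla_{x'}Y\in C^{0,\sigma},\qquad t^s\partial_tY\in C^{0,\theta}\ \text{ for all }\theta<1-\sigma,
\]
and $t^s\partial_tY\le0$ on $\{t=0\}$. If $Y(0)=0$, then $\nabla_{x'}Y(0)=0$ because $Y(\cdot,0)\ge0$. Integration in $t$ gives $Y=a\,t^{1-s}+O(|x|^{2\sigma+\theta})$ with a constant $a\le0$. All the claims follow.
\end{proof}

\subsection{Improvement of flatness}
We treat two-phase points first.

\begin{lemma}\label{l:two}
For every $\alpha\in(-s,\sigma]$ there is $\eps_0>0$ with the following property. Let $u$ be a minimizer in $B_1$ with $0\in\Gtp$ and
\[
|G_c(w)-x_d|\le\eps\quad\text{in }B_1,\qquad0\le c\le\eps_0,\quad0<\eps\le\eps_0.
\]
If $\alpha=\sigma$, assume also that $|\{u=0\}|=0$. Then there are $\rho\in[\eps_0,\frac12]$, $c'\ge0$ and a unit vector $e$ such that
\[
|e-e_d|+|c'-c|\le\eps/\eps_0,\qquad|G_{c'}(w)-x\cdot e|\le\eps\rho^{1+\alpha}\quad\text{in }B_\rho.
\]
\end{lemma}

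\begin{proof}
Suppose that the statement with $\eps_0=1/k$ fails for $u_k,c_k,\eps_k$. Write $z_k:=G_{c_k}(w_k)=x_d+\eps_kv_k$, so that $|v_k|\le1$, and let $m_k,\E_k$ correspond to $c_k$. We may assume that $c_k/\eps_k\to\ell\in[0,\infty]$. By \eqref{e:z}, on compact subsets of $B_1\setminus H$ we have
\begin{equation}\label{e:vk}
\Delta v_k+b_k(\nabla z_k+e_d)\cdot\nabla v_k=0,
\end{equation}
with bounded coefficients. So, up to a subsequence, $v_k\to v$ in $C^1_{\rm loc}(B_1\setminus H)$.

\smallskip\noindent\textit{Step 1: the zero set becomes the jump.}
Let $f_k=x_d+\eps_kg_k$ be Lipschitz functions with $\E_k(f_k,B_{3/4})\le C\eps_k^2$, where the $g_k$ are uniformly bounded and converge a.e. to $g$. By lower semicontinuity, $g$ has finite weighted energy on each half-ball. We have
\[
\partial_dg_k=-\eps_k^{-1}\ind_{\{f_k=0\}}+\ind_{\{f_k\ne0\}}\partial_dg_k.
\]
The first term is supported within distance $C\eps_k$ of $H$. The second is bounded in $L^2$, because $m_k(f_k)\ge1/C$ in $\{f_k\neq0\}$. Taking the singular part of the distributional limit, we get
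\begin{equation}\label{e:jump}
\eps_k^{-1}\ind_{\{f_k=0\}}\,dx\rightharpoonup[g]\,dx'\qquad\text{in }B_{3/4}.
\end{equation}
By \eqref{e:cacc} this applies to $z_k$, so $[v]\ge0$. Since $c_k|\{z_k=0\}\cap B_{3/4}|\le C\eps_k^2$, we have $[v]=0$ if $\ell=\infty$. Thus $v$ is admissible. We also have $[v]=0$ if $\alpha=\sigma$.

\smallskip\noindent\textit{Step 2: $v$ minimizes $\LL_\ell$.}
Let $\varphi^+\le\varphi^-$ be Lipschitz functions in $B_{3/4}$, equal to each other if $\ell=\infty$, with $\varphi^+\ge2$ outside $B_{2/3}$. Let $\varphi:=\varphi^\pm$ in $\{\pm x_d>0\}$. We claim that
\begin{equation}\label{e:submin}
\LL_\ell(v)\le\LL_\ell(\min\{v,\varphi\}).
\end{equation}
By adding small positive constants to $\varphi^\pm$ and passing to the limit, we may assume $|\{v=\varphi\}|=0$. Set
\[
\phi_k:=\med(x_d+\eps_k\varphi^+,\,0,\,x_d+\eps_k\varphi^-),\qquad S_k:=\{z_k>\phi_k\}\subset B_{2/3},\qquad f_k:=\min\{z_k,\phi_k\}.
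\]
The inequality $\E_k(z_k,S_k)\le\E_k(\phi_k,S_k)$ reads
\[
\int_{S_k\cap\{z_k\ne0\}}m_k(z_k)|\nabla v_k|^2+\frac{c_k}{\eps_k}\int\frac{\ind_{\{z_k=0\}}-\ind_{\{f_k=0\}}}{\eps_k}
\le\sum_\pm\int_{S_k\cap\{\pm\phi_k>0\}}m_k(\phi_k)|\nabla\varphi^\pm|^2.
\]
The strip $\{|x_d|<\delta\}$ contributes at most $C(\delta+\eps_k)^{1+s}$ to the right-hand side, which therefore tends to $\int_{\{v>\varphi\}}\omega(x_d)|\nabla\varphi|^2$. We apply Fatou's lemma to the first term. If $\ell<\infty$, the second term tends to $\ell\int([v]-[\min\{v,\varphi\}])$ by \eqref{e:jump}. If $\ell=\infty$, it is non-negative because $|\{\phi_k=0\}|=0$. This proves \eqref{e:submin}.

Now let $g$ be admissible, with $g=v$ outside $B_{1/2}$. Truncation does not increase $\LL_\ell$, so we may assume $|g|\le1$. We approximate $g$ in the weighted $H^1$ norm by admissible functions $g_j$, with $|g_j|\le1$, which are Lipschitz on each half-ball. (In the variables $X,Y$ of Lemma \ref{l:linear}, one approximates $X$, $Y_+$ and $Y_-$ separately, and $Y_-$ has zero trace.) Let $\eta\ge0$ be smooth, with $\eta=0$ in $B_{1/2}$ and $\eta=5$ outside $B_{2/3}$. Then \eqref{e:submin} applies to $\varphi=g_j+\eta$, with
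\[
\varphi^+:=\varphi-[g_j](x')\ind_{\{x_d<0\}},\qquad\varphi^-:=\varphi+[g_j](x')\ind_{\{x_d>0\}}.
\]
As $j\to\infty$ we obtain $\LL_\ell(v)\le\LL_\ell(\min\{v,g\})$. By symmetry, $\LL_\ell(v)\le\LL_\ell(\max\{v,g\})$. Adding the two inequalities gives $\LL_\ell(v)\le\LL_\ell(g)$.

\smallskip\noindent\textit{Step 3: uniform bounds near $H$.}
Fix $x_0\in H\cap\overline B_{1/4}$ and $\kappa\in(0,1)$. By Lemma \ref{l:linear} and $[v]\ge0$, there is $r>0$ such that $v\le v(x_0-)+\kappa/2$ in $B_{2r}(x_0)\setminus H$. For $\delta<r$, let $U:=\{|x'-x_0'|<r,\ |x_d|<\delta\}$. With $R_k:=r^2/(8\eps_k)$, set
\begin{align*}
q_k(x)&:=|x-x_0+R_ke_d|-R_k+\eps_k\big(v(x_0-)+\kappa\big)\\
&\phantom{:}=x_d+\eps_k\big(v(x_0-)+\kappa+4r^{-2}|x'-x_0'|^2\big)+O(\eps_k^2).
\end{align*}
Then $|\nabla q_k|=1$ and $|\Delta q_k|\le K_k/3$ in $U$, with $K_k:=C\eps_k/r^2$. By \eqref{e:GK}, we can fix $\delta$ so small that $|G_{c_k,K_k}(w_k)-z_k|\le\kappa\eps_k/4$ in $U$ for large $k$. It follows that $G_{c_k,K_k}(w_k)\le q_k$ on $\partial U$. Here we use $v_k\to v$ on the two bases, and $|v_k|,|v|\le1$ on the lateral boundary. By Lemma \ref{l:comp}(i), the inequality holds in $U$. Together with the symmetric lower bound, this gives
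\begin{equation}\label{e:unif}
v(x_0+)-3\kappa\le v_k\le v(x_0-)+3\kappa
\end{equation}
in a fixed neighborhood of $x_0$, for large $k$.

We claim that $v(0\pm)=0$. If $\ell=\infty$, this follows from \eqref{e:unif}, $[v]=0$ and $v_k(0)=0$. If $\ell<\infty$, then by \eqref{e:G} and \eqref{e:GK} we can also arrange that $|G_{0,K_k}(w_k)-z_k|\le\kappa\eps_k/4$ in $U$. We repeat the argument at $x_0=0$ with $v(0+)$ in place of $v(0-)$, using Lemma \ref{l:comp}(iii). We obtain $G_{0,K_k}((w_k)_+)\le(q_k)_+$ in $U$. Since $0\in\partial\{w_k>0\}$, we must have $q_k(0)\ge0$. As $\kappa$ is arbitrary, $v(0+)\ge0$. By symmetry $v(0-)\le0$, and $[v]\ge0$ gives the claim.

\smallskip\noindent\textit{Step 4: conclusion.}
Let $\xi$ and $N$ be given by Lemma \ref{l:linear}. That lemma applies with an exponent larger than $\alpha$, so there is $\rho\le1/4$ such that $|v-\xi\cdot x'-N\Theta(x_d)|\le\frac12\rho^{1+\alpha}$ in $B_\rho\setminus H$. By \eqref{e:unif} and a covering argument, $v_k$ satisfies the same bound in $B_\rho$, up to $o(1)$. Set
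\[
e_k:=\frac{(\eps_k\xi,1)}{|(\eps_k\xi,1)|},\qquad c_k':=(c_k+\eps_kN)_+.
\]
Since $N\ge-\ell$, we have $(c_k'-c_k)/\eps_k\to N$. Since $\partial_cG_c\to-\Theta$ locally uniformly as $c\to0$, we get
\[
G_{c_k'}(w_k)-x\cdot e_k=\eps_k\big(v_k-\xi\cdot x'-N\Theta(x_d)+o(1)\big).
\]
So the conclusion of the lemma holds for large $k$, a contradiction.
\end{proof}

In the absence of two-phase points, $u_+$ need not be a one-phase minimizer in the whole ball, since competitors may overlap $\Omega^-$. For this reason we also prove the one-phase statement.

\begin{lemma}\label{l:one}
There is $\eps_0>0$ with the following property. Let $u$ be a minimizer in $B_1$ with $\Gtp=\emptyset$ and $0\in\Gamma^+$, and assume that $(x_d-\eps)_+\le w_+\le(x_d+\eps)_+$ in $B_1$, with $0<\eps\le\eps_0$. Then there are $\rho\in[\eps_0,\frac12]$ and a unit vector $e$ such that $|e-e_d|\le\eps/\eps_0$ and
\[
(x\cdot e-\eps\rho^{1+\sigma})_+\le w_+\le(x\cdot e+\eps\rho^{1+\sigma})_+\qquad\text{in }B_\rho.
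\]
\end{lemma}

\begin{proof}
We argue again by contradiction, with $c=0$. Write $w_k=x_d+\eps_kv_k$ in $\Omega_k^+$. As before, $v_k\to v$ in $C^1_{\rm loc}(B_1\cap\{x_d>0\})$. Let $\eta$ be smooth, with $\eta=-2$ in $B_{3/4}$ and $\eta=2$ outside $B_{7/8}$. The competitor $\min\{w_k,(x_d+\eps_k\eta)_+\}$ gives
\[
\int_{\Omega_k^+\cap B_{3/4}}\omega(w_k)|\nabla v_k|^2\le C.
\]
Multiplying $1\le2\partial_dw_k+|\nabla w_k-e_d|^2$ by $\omega(w_k)$ and integrating, we also find
\[
\int_{\Omega_k^+\cap B_{3/4}\cap\{x_d<\delta\}}\omega(w_k)\le C(\delta+\eps_k)^{1+s}.
\]
These two bounds allow us to pass to the limit in \eqref{e:inner}. We get $\int_{\{x_d>0\}}x_d^s\nabla v\cdot\nabla\zeta=0$ for all $\zeta\in C_c^\infty(B_{3/4})$. By \eqref{e:ode}, $v$ is continuous up to $H$ and $v=v(0)+\xi\cdot x'+O(|x|^2)$.

We claim that, for $x_0\in H\cap\overline B_{1/4}$ and $\kappa\in(0,1)$,
\begin{equation}\label{e:unif1}
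\big(x_d+\eps_k(v(x_0)-3\kappa)\big)_+\le(w_k)_+\le\big(x_d+\eps_k(v(x_0)+3\kappa)\big)_+
\end{equation}
in a fixed neighborhood of $x_0$, for large $k$. The upper bound follows from Lemma \ref{l:comp}(iii), as in Step 3 above. For the lower bound, choose $U,R_k,K_k$ as in that step and let
\[
q_k:=R_k-|x-x_0-R_ke_d|+\eps_k(v(x_0)-\kappa),\qquad Z_k:=q_k-G_{0,-K_k}((w_k)_+).
\]
Then $Z_k\le0$ on $\partial U$. Suppose that $\tau:=\max_{\overline U}Z_k>0$. The compact set $\{Z_k=\tau\}$ lies in $\overline{\Omega_k^+}$, because $q_k$ has no local maxima. Since there are no two-phase points, this set has a neighborhood $U'\Subset U$ in which $w_k\ge0$. On $\partial U'$ we have $Z_k\le\tau'$ for some $\tau'\in(0,\tau)$. Lemma \ref{l:comp}(ii), applied to $q_k-\tau'$, gives $Z_k\le\tau'$ in $U'$. This is absurd, so \eqref{e:unif1} holds.

Since $0\in\partial\Omega_k^+$, \eqref{e:unif1} gives $v(0)=0$. We conclude as in Step 4, using $\sigma<1$.
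\end{proof}

\subsection{Pointwise expansions}
We now iterate the two lemmas.

\begin{lemma}\label{l:exp}
For every $\alpha\in(-s,\sigma)$ there is $\eps_1>0$ with the following property. Let $u$ be a minimizer in $B_2$ with $0\in\Gtp$ and $|w-x_d|\le\eps\le\eps_1$ in $B_2$. Then, for every $y\in\Gtp\cap B_1$, there are a unit vector $e_y$ and $c_y\ge0$ such that $|e_y-e_d|+c_y\le C\eps$ and
\begin{equation}\label{e:exp2}
|G_{c_y}(w(y+x))-x\cdot e_y|\le C\eps|x|^{1+\alpha}\qquad\text{for }|x|<1.
\end{equation}
Set $c_y:=0$ for $y\in\Gamma^+\setminus\Gtp$. Then, for every $y\in\Gamma^+\cap B_{1/8}$, there is a unit vector $e_y$ with $|e_y-e_d|\le C\eps$ and
\begin{equation}\label{e:exp1}
(x\cdot e_y-C\eps|x|^{1+\alpha})_+\le G_{c_y}(w_+(y+x))\le(x\cdot e_y+C\eps|x|^{1+\alpha})_+\qquad\text{for }|x|<\tfrac12.
\end{equation}
\end{lemma}

\begin{proof}
Let $y\in\Gtp\cap B_1$, so that $|y_d|\le\eps$. We start from radius $1$, direction $e_d$ and $c=0$, and we iterate Lemma \ref{l:two}, rescaling by \eqref{e:G}. We obtain radii $r_j$ with $\eps_0\le r_{j+1}/r_j\le\frac12$, unit vectors $\nu_j$ and numbers $c_j\ge0$ such that
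\[
|G_{c_j}(w(y+x))-x\cdot\nu_j|\le2\eps r_j^{1+\alpha}\ \text{ in }B_{r_j},\qquad
|\nu_{j+1}-\nu_j|+r_j^{-s}|c_{j+1}-c_j|\le C\eps r_j^\alpha.
\]
Since $\alpha+s>0$, the $c_j$ stay below $C\eps$. So the iteration continues indefinitely if $\eps_1$ is small. The limits $e_y$ of $\nu_j$ and $c_y$ of $c_j$ satisfy \eqref{e:exp2}, by \eqref{e:G}.

Now let $y\in(\Gamma^+\setminus\Gtp)\cap B_{1/8}$. Let $y_0$ be a nearest point of $\Gtp$ and $r:=|y-y_0|<1/8$. We rescale $B_{4r}(y_0)$ to $B_1$ and rotate $e_{y_0}$ to $e_d$. Then the hypothesis of \eqref{e:cacc} holds with $c'=c_{y_0}(4r)^{-s}$ and $\eps'=C\eps r^\alpha$. The image of $B_r(y)$ is a ball of radius $1/4$, contained in $B_{1/2}$, centered within $\eps'$ of $H$, and free of two-phase points. Take a standard bump function $\zeta$ supported in this ball. Then $\int_{\Omega^+}\partial_d\zeta\le-1/C$. By \eqref{e:inner}, \eqref{e:cacc} and the energy bound in Lemma \ref{l:blowup}(a), we get $c'\le C\eps'$, that is,
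\[
c_{y_0}\le C\eps r^{\alpha+s}.
\]
By \eqref{e:exp2} at $y_0$ and \eqref{e:G}, it follows that $|w(y+x)-x\cdot e_{y_0}|\le C\eps\rho^{1+\alpha}$ in $B_\rho$, for $r\le\rho\le\frac12$. Below the scale $r$ we iterate Lemma \ref{l:one}. This yields $e_y$, with $|e_y-e_{y_0}|\le C\eps r^\alpha$, satisfying \eqref{e:exp1}.
\end{proof}

Let us compare \eqref{e:exp1} at two points $y,y'$, at the scale $|y-y'|$. Looking first at the positivity sets, and then at the value of $w$ at $y+|y-y'|e_y$, we find
\begin{equation}\label{e:holder}
|e_y-e_{y'}|\le C\eps|y-y'|^\alpha,\qquad|c_y-c_{y'}|\le C\eps|y-y'|^{\alpha+s}.
\end{equation}
By \eqref{e:exp1} and \eqref{e:holder}, near the origin $\Omega^+$ is the epigraph of a $C^{1,\alpha}$ function $h^+$ with small gradient. Likewise, $\Omega^-$ is the subgraph of a $C^{1,\alpha}$ function $h^-\le h^+$.

\subsection{The hodograph transform and the exponent $\sigma$}
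Fix $\alpha\in(\max\{-s,2\sigma/3\},\sigma)$, let $u$ be as in Lemma \ref{l:exp}, and set
\[
\Gamma_0:=\{y\in\Gtp\cap B_{1/8}:c_y=0\}.
\]
By \eqref{e:holder}, this set is relatively closed.

\begin{lemma}\label{l:endpoint}
There are $C,r_0>0$ such that $|w(y+x)-x\cdot e_y|\le C|x|^{1+\sigma}$ for every $y\in\Gamma_0\cap B_{1/16}$ and $|x|\le r_0$.
\end{lemma}

\begin{proof}
We choose coordinates so that $y=0$ and $e_y=e_d$.

\smallskip\noindent\textit{Step 1: the change of variables.}
Let $x\in\Omega^+$ be close to $0$, let $y'$ be a nearest point of $\Gamma^+$, and set $\delta:=|x-y'|\le|x|$. In $B_{\delta/2}(x)$, the function $G_{c_{y'}}(w)-(\,\cdot-y')\cdot e_{y'}$ is $O(\delta^{1+\alpha})$ and solves an equation like \eqref{e:vk} with drift $O(1/\delta)$. Interior estimates and \eqref{e:holder} give
\[
|\nabla w(x)-e_d|\le C\big(\delta^\alpha+|e_{y'}-e_d|+c_{y'}\delta^{-s}\big)\le C|x|^\alpha.
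\]
The same bound holds in $\Omega^-$. So the map $x\mapsto(x',w(x))$ is invertible in each phase near $0$. We write its inverse as $(x',t)\mapsto(x',t-g(x',t))$. In a ball of fixed radius, $g$ is Lipschitz on each side of $\{t=0\}$, and
\[
[g]\ge0,\qquad g(0\pm)=0,\qquad|\nabla g|\le Cr^\alpha\ \text{ in }B_r.
\]
With $c=0$, the excess becomes (compare \cite[Section 2]{CT})
\[
\int\omega(w)|\nabla w-e_d|^2\,dx=\int\omega(t)F(\nabla g)\,dx'dt,\qquad F(\xi):=\frac{|\xi|^2}{1-\xi_d}.
\]
Conversely, let $\tilde g$ agree with $g$ outside a small ball and be Lipschitz on each side, with $|\nabla\tilde g|\le\frac12$ and $[\tilde g]\ge0$. It defines a competitor for $w$, which vanishes between the graphs of the two traces of $-\tilde g$. Hence $g$ minimizes the right-hand side in this class.

\smallskip\noindent\textit{Step 2: almost monotonicity.}
Let $n:=d+s$ and $\vartheta:=3\alpha-2\sigma>0$. For $\kappa\in[1,1+\sigma]$, set
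\[
\mathcal D(g,r):=\int_{B_r}\omega|\nabla g|^2,\qquad
\mathcal H_\kappa(r):=\frac1{r^{n-1+2\kappa}}\int_{\partial B_r}\omega g^2,\qquad
\mathcal W_\kappa(r):=\frac{\mathcal D(g,r)}{r^{n-2+2\kappa}}-\kappa\mathcal H_\kappa(r).
\]
The $\kappa$-homogeneous extension $\tilde g$ of $g|_{\partial B_r}$ is a competitor, with $|\nabla\tilde g|\le Cr^\alpha$ in $B_r$. Since $F(\xi)=|\xi|^2+O(|\xi|^3)$, we have $\mathcal D(g,r)\le\mathcal D(\tilde g,r)+Cr^{n+3\alpha}$. Thus, for a.e. small $r$,
\[
\mathcal W_\kappa'(r)=\frac{n-2+2\kappa}{r^{n-1+2\kappa}}\big(\mathcal D(\tilde g,r)-\mathcal D(g,r)\big)+\frac1{r^{n-2+2\kappa}}\int_{\partial B_r}\omega\Big(\partial_rg-\frac{\kappa g}r\Big)^2\ge-Cr^{\vartheta-1},
\]
with $C$ independent of $\kappa$.

For any $\alpha'\in(\alpha,\sigma)$, Lemma \ref{l:exp} applies with exponent $\alpha'$ to a small rescaling of $w$. The resulting expansion at $0$ has the same $e_y$ and $c_y$, so $g=O(r^{1+\alpha'})$ in $B_r$. Hence $\mathcal H_\kappa(0+)=0$ for every $\kappa<1+\sigma$, and so $\mathcal W_\kappa(r)\ge-Cr^\vartheta$. By continuity, this bound also holds for $\kappa=1+\sigma$.

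The variations $(1+\tau\eta)g$, with $\eta$ a radial cut-off, are allowed for small $\tau$ of either sign. They give $\mathcal D(g,r)=\int_{\partial B_r}\omega g\,\partial_rg+O(r^{n+3\alpha})$ for a.e. $r$. Therefore
\[
\mathcal H_{1+\sigma}'(r)=\frac2r\,\mathcal W_{1+\sigma}(r)+O(r^{\vartheta-1})\ge-Cr^{\vartheta-1}.
\]
Integrating from $r$ to a fixed radius, we get $\mathcal H_{1+\sigma}(r)\le C$. Hence $\int_{B_r}\omega g^2\le Cr^{n+2+2\sigma}$.

\smallskip\noindent\textit{Step 3: the pointwise bound.}
For $\lambda\in\R$, a cut-off $\eta$ and small $\tau>0$, the variations $g\mp\tau\eta^2(g-\lambda)_\pm$ preserve the order of the traces. They yield
\[
\int\omega\eta^2|\nabla(g-\lambda)_\pm|^2\le C\int\omega(g-\lambda)_\pm^2|\nabla\eta|^2.
\]
We apply De Giorgi's iteration, using the weighted Sobolev inequality of \cite{FKS} on each half-ball. This gives $\sup_{B_{r/2}}g^2\le Cr^{-n}\int_{B_r}\omega g^2\le Cr^{2+2\sigma}$. The lemma follows, since $w(x)-x_d=g(x',w(x))$ in $\Omega^\pm$, while in $\{w=0\}$ the number $-x_d$ lies between the two traces of $g$.
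\end{proof}

\begin{proof}[Proof of Proposition \ref{p:flat}]
Let $r_1>0$ be small and $y\in\Gamma^+\cap B_{1/32}$. We show that, for every $\rho\le r_1$, the set $\Gamma^+\cap B_\rho(y)$ lies within $C\rho^{1+\sigma}$ of a hyperplane through $y$. This implies $h^+\in C^{1,\sigma}$, and the argument for $h^-$ is the same.

If $y\in\Gamma_0$, we use Lemma \ref{l:endpoint}. Otherwise, let $r:=\min\{\dist(y,\Gamma_0),r_1\}>0$. If $r<r_1$, Lemma \ref{l:endpoint} at a nearest point $y_0\in\Gamma_0$ gives
\[
|w(y+x)-x\cdot e_{y_0}|\le C\rho^{1+\sigma}\quad\text{in }B_\rho,\qquad\text{for }r/2\le\rho\le r_1.
\]
If $r=r_1$, we use \eqref{e:exp2} or \eqref{e:exp1} at $y$. In both cases the rescaled flatness at the scale $r/2$ is small if $r_1$ is small, and it is at most $Cr^\sigma$ once $r_1$ is fixed.

It remains to treat the scales below $r/2$. By \eqref{e:holder}, the set $\Gamma^+\setminus\Gamma_0$ is, in $B_{1/8}$, the disjoint union of two relatively open sets: the one-phase points, and the two-phase points $y'$ with $c_{y'}>0$. The part of the graph $\Gamma^+$ over the disc of radius $r/2$ around the projection of $y$ is connected and avoids $\Gamma_0$. So it lies in one of these two sets. In the first case $B_{r/2}(y)\cap\Gtp=\emptyset$, and we iterate Lemma \ref{l:one}. In the second case $h^+=h^-$ on that disc, so $|\{u=0\}\cap B_{r/2}(y)|=0$, and we iterate Lemma \ref{l:two} with exponent $\sigma$.
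\end{proof}

\section{Sign-changing cones}\label{s:cones}

In this section we remove the flatness assumption by means of the following classification.

\begin{proposition}\label{p:cone}
If $u$ is a minimizing cone in $\R^d$ which takes both signs, then $w=x\cdot e$ for some unit vector $e$.
\end{proposition}

\subsection{The gradient of a cone}
For cones, Theorem \ref{t:gradient} improves to a sharp inequality.

\begin{lemma}\label{l:strict}
Let $u$ be a sign-changing minimizing cone. Then $|\nabla w|\le1$. Moreover, either $w=x\cdot e$ for a unit vector $e$, or $|\nabla w|<1$ everywhere in one of the sets $\Omega^+$, $\Omega^-$.
\end{lemma}

\begin{proof}
By Theorem \ref{t:gradient}, for $x\in\Omega^\pm$ and small $r$,
\[
|\nabla w(x)|^2=|\nabla w(rx)|^2\le1+C|rw(x)|^{-s}.
\]
Letting $r\to0$ gives $|\nabla w|\le1$, that is, $P:=|\nabla u|^2-W(u)\le0$. By homogeneity $\nabla u\ne0$ in $\Omega^\pm$, so \eqref{e:modica} gives $LP\ge0$ there. If $P$ vanishes at a point of $\Omega^\pm$, then it vanishes on the whole connected component, by the strong maximum principle. On that component $|\nabla w|=1$, and $\Delta w=0$ by \eqref{e:z}. Bochner's formula shows that $w$ is linear there, so the component is a half-space. If this happens in both phases, the two half-spaces are complementary and $w=x\cdot e$.
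\end{proof}

\subsection{A two-point maximum principle}
We minimize the distance between a point of each phase, corrected by two functions of the heights. The corrections push the minimum away from the free boundaries.

\begin{proof}[Proof of Proposition \ref{p:cone}]
Suppose that the statement is false. Among all counterexamples, take one that depends, up to a rotation, on the least possible number $k$ of variables. If $k=1$, then \eqref{e:z} gives $|\nabla w|=1$ in both phases, which is impossible for a counterexample. So $k\ge2$. By Lemma \ref{l:strict}, we may assume that
\[
|\nabla w|<1\ \text{ in }\Omega^+,\qquad|\nabla w|\le1\ \text{ in }\Omega^-.
\]
Let $S$ be the unit sphere of $\R^k$, with geodesic distance $\theta$. Set
\[
\Sigma^\pm:=\Omega^\pm\cap S,\qquad\theta_0:=\theta(\Sigma^+,\Sigma^-)\in[0,\pi),\qquad a:=\arcsin|w|.
\]
On $S$ we have $1-|\nabla w|^2=\cos^2a\,(1-|\nabla_Sa|^2)$. Hence $a$ is $1$-Lipschitz, and $|\nabla_Sa|<1$ in $\Sigma^+$. Where $0<a<\pi/2$, equation \eqref{e:z} with $c=0$ becomes
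\begin{equation}\label{e:a}
\Delta_Sa=-(k-2)\tan a+\frac{\varrho'(a)}{2\varrho(a)}\big(1-|\nabla_Sa|^2\big),\qquad\varrho(t):=(\sin t)^s\cos^2t.
\end{equation}

\smallskip\noindent\textit{Step 1: the corrections.}
We will choose three small positive numbers: first $a_0$, then $\kappa$, and finally $\eps\le\kappa$. Let $\kappa_+:=\kappa$ and $\kappa_-:=-\kappa/2$. For $0\le t\le2a_0$, define
\[
\Pi_\pm(t):=\frac1{\varrho(t)}\Big(\eps+2\kappa_\pm\int_0^t\varrho\Big),\qquad F_\pm(t):=\int_0^t(1-\Pi_\pm)^{-1/2}.
\]
Then $|F_\pm'-1|\le C\kappa$. For $\eps=0$, we have
\begin{equation}\label{e:F0}
F_\pm(t)-t=\frac{\kappa_\pm t^2}{2(1+s)}\big(1+O(t)\big).
\end{equation}
For fixed $\eps>0$, there is $A>0$ such that
\begin{equation}\label{e:F1}
F_\pm(t)\ge t+At^{1-s}\qquad\text{for all small }t.
\end{equation}
At a point where $|\nabla_SF_\pm(a)|=1$, we have $|\nabla_Sa|^2=1-\Pi_\pm(a)$. There \eqref{e:a} gives
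\begin{equation}\label{e:lapF}
\Delta_SF_\pm(a)=F_\pm'(a)\Big(\frac{(\varrho\Pi_\pm)'(a)}{2\varrho(a)}-(k-2)\tan a\Big)=F_\pm'(a)\big(\kappa_\pm-(k-2)\tan a\big).
\end{equation}
Let $(\bar x,\bar y)$ minimize
\[
\mathcal G(x,y):=\theta(x,y)-F_+(a(x))-F_-(a(y))
\]
on the compact set $\{(x,y)\in\overline{\Sigma^+}\times\overline{\Sigma^-}:a(x)\le a_0,\ a(y)\le2a_0\}$. The function $a$ vanishes at any pair realizing the distance $\theta_0$, so $\mathcal G(\bar x,\bar y)\le\theta_0$. In particular, $\bar\theta:=\theta(\bar x,\bar y)\le\theta_0+4a_0<\pi$.

\smallskip\noindent\textit{Step 2: $a(\bar x)<a_0$ and $a(\bar y)<2a_0$.}
Let $d^\pm$ be the distance from $S\setminus\Sigma^\pm$. Following a minimizing geodesic from $x\in\overline{\Sigma^+}$ to $y\in\overline{\Sigma^-}$, we see that
\begin{equation}\label{e:theta}
\theta(x,y)\ge\theta_0+d^+(x)+d^-(y)\ge\theta_0+a(x)+a(y).
\end{equation}
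Since $|\nabla_Sa|<1$ in $\Sigma^+$, there is $\delta>0$ such that $d^+\ge a_0+\delta$ on the compact set $\Sigma^+\cap\{a=a_0\}$. So, if $a(x)=a_0$, then $\mathcal G(x,y)\ge\theta_0+\delta-C\kappa>\theta_0$ for small $\kappa$. If $a(y)=2a_0$, then
\[
\mathcal G(x,y)\ge\theta_0-\big(F_+(a_0)-a_0\big)+\big(2a_0-F_-(2a_0)\big).
\]
For $\eps=0$, by \eqref{e:F0}, the right-hand side equals $\theta_0+\frac{\kappa a_0^2}{2(1+s)}(1+O(a_0))$, which is larger than $\theta_0$. It remains larger than $\theta_0$ for small $\eps>0$.

\smallskip\noindent\textit{Step 3: $\bar x\ne\bar y$.}
If $\bar x=\bar y$, then $\bar x\in\Gtp$ and $\min\mathcal G=0$. By Lemma \ref{l:blowup}(b), some blow-up at $\bar x$ is a sign-changing minimizing cone. It is also invariant in the direction $\bar x$, so it depends on at most $k-1$ variables. By the choice of $k$, it equals $x\cdot e$, for a unit vector $e\in\R^k$ orthogonal to $\bar x$.

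Fix $\alpha\in(-s,\sigma)$ and apply Lemma \ref{l:exp} to a rescaling at $\bar x$. Let $x_t:=\bar x\cos t+e\sin t$. Since $|w|\ge|G_c(w)|$, \eqref{e:exp2} shows that $x_{\pm t}\in\Sigma^\pm$ and $a(x_{\pm t})\ge t-Ct^{1+\alpha}$ for small $t>0$. By \eqref{e:F1} and $\alpha>-s$,
\[
\mathcal G(x_t,x_{-t})\le Ct^{1+\alpha}-At^{1-s}<0\qquad\text{for small }t>0,
\]
a contradiction.

\smallskip\noindent\textit{Step 4: $a(\bar x)>0$ and $a(\bar y)>0$.}
Suppose that $a(\bar x)=0$, so that $\bar x\in\Gamma^+$. For $x\in\Sigma^+$ near $\bar x$, minimality and \eqref{e:F1} give
\[
a(x)+Aa(x)^{1-s}\le\theta(x,\bar y)-\bar\theta.
\]
Let $\mathcal C\subset\R^d$ be the product of $\R^{d-k}$ with the cone over the cap $\{\theta(\cdot,\bar y)<\bar\theta\}$. For $r$ near $1$, the distance from $rx$ to $\mathcal C$ is $r\sin(\theta(x,\bar y)-\bar\theta)$, while $w(rx)=r\sin a(x)$. Hence
\[
w+\tfrac A2w^{1-s}\le\dist(\cdot,\mathcal C)\qquad\text{in }\Omega^+\text{ near }\bar x.
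\]
Since $0<\bar\theta<\pi$, the set $\mathcal C$ contains a ball with $\bar x$ on its boundary. This contradicts Lemma \ref{l:nondeg}(b). The argument for $\bar y$ is the same.

\smallskip\noindent\textit{Step 5: the second variation.}
By the previous steps, $\mathcal G$ is smooth near $(\bar x,\bar y)$ and has an unconstrained local minimum there. Set $a_+:=a(\bar x)$, $a_-:=a(\bar y)$ and $z_\pm:=F_\pm(a)$. The first order conditions give $|\nabla_Sz_+(\bar x)|=|\nabla_Sz_-(\bar y)|=1$, so \eqref{e:lapF} applies. Moving one point at a time along the geodesic that joins them, we see that the second derivatives of $z_\pm$ in that direction are non-positive.

Let $E\in\R^k$ be a unit vector orthogonal to $\bar x$ and $\bar y$, and let $p_\pm:=\cos a_\pm$. We move $\bar x$ and $\bar y$ along the geodesics with initial velocities $p_+E$ and $p_-E$. At time $t$, their distance $\theta_t$ satisfies
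\[
\cos\theta_t=\cos(p_+t)\cos(p_-t)\cos\bar\theta+\sin(p_+t)\sin(p_-t).
\]
So the second derivative of $\theta_t$ at $t=0$ is $I(\bar\theta)$, where
\[
I(\theta):=\frac{(p_+^2+p_-^2)\cos\theta-2p_+p_-}{\sin\theta},\qquad
I'(\theta)=-\frac{p_+^2+p_-^2-2p_+p_-\cos\theta}{\sin^2\theta}\le0.
\]
By \eqref{e:theta} we have $\bar\theta\ge a_++a_-$. Hence
\[
p_+^2\nabla_S^2z_+(\bar x)[E,E]+p_-^2\nabla_S^2z_-(\bar y)[E,E]\le I(a_++a_-)=-\sum_\pm\sin a_\pm\cos a_\pm.
\]
We sum over $k-2$ orthonormal choices of $E$ and add the geodesic direction. This gives
\[
p_+^2\Delta_Sz_+(\bar x)+p_-^2\Delta_Sz_-(\bar y)\le-(k-2)\sum_\pm\sin a_\pm\cos a_\pm.
\]
Substituting \eqref{e:lapF}, we obtain
\[
\kappa\Big(p_+^2F_+'(a_+)-\frac12p_-^2F_-'(a_-)\Big)\le(k-2)\sum_\pm\big(F_\pm'(a_\pm)-1\big)\sin a_\pm\cos a_\pm\le C\kappa a_0,
\]
where $C$ depends only on $d$ and $s$. For small $a_0$ and $\kappa$, the left-hand side is at least $\kappa/4$. This is a contradiction once $Ca_0<1/4$.
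\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:blowup}(b) and Proposition \ref{p:cone}, the functions $w(x_0+r\,\cdot)/r$ converge locally uniformly to some $x\cdot e$ along a sequence $r\to0$. After a rotation, Proposition \ref{p:flat} applies to one of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:liouville}]
By Lemma \ref{l:blowup}(c) and Proposition \ref{p:cone}, there are $R_j\to\infty$ and a unit vector $e$ such that $w(R_j\,\cdot)/R_j\to x\cdot e$ locally uniformly. The limit does not depend on the choice of the origin.

Suppose first that $\Gtp\ne\emptyset$, and place the origin at a two-phase point. Fix $\alpha\in(-s,\sigma)$. We apply \eqref{e:exp2} to the rescalings and scale back. This gives $e_j\to e$ and $c_j\to0$ such that
\[
|G_{c_j}(w(x))-x\cdot e_j|\le CR_j^{-\alpha}|x|^{1+\alpha}\qquad\text{in }B_{R_j}.
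\]
Letting $j\to\infty$, we get $w=x\cdot e$.

If $\Gtp=\emptyset$, take $y^\pm\in\Gamma^\pm$. We iterate Lemma \ref{l:one} at $y^\pm$, starting from the scale $R_j$, and let $j\to\infty$ in the same way. We obtain $w_\pm=((x-y^\pm)\cdot e)_\pm$. Since the phases are disjoint, $y^-\cdot e\le y^+\cdot e$, and the proof is complete.
\end{proof}

\end{document}
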